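\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cyl}{\mathrm{cyl}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

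\title[$C^{1,\alpha}$-Rectifiability of Singular Sets]{$C^{1,\alpha}$-Rectifiability and the Singular Set of Minimizing Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Naber and Valtorta, the singular set of a minimizing harmonic map $u:\Omega\subseteq\R^n\to N$ is covered, up to an $\cH^{n-3}$-null set, by countably many $C^1$ submanifolds of dimension $n-3$. We prove that for every closed real analytic target the submanifolds can be taken of class $C^{1,\alpha}$ for all $\alpha<1$. At almost every singular point the scale invariant energy of $u$ in the directions tangent to the singular set decays like $r^{2\alpha}$, and this rate is sharp up to the endpoint. The same holds in every stratum, on the part where the tangent maps have smooth links. We assume neither integrability nor strict stability of the tangent maps, and the singular set may have gaps.

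For smooth targets we obtain the same conclusions outside the set of points at which the negative Jacobi eigenvalues of the tangent maps fill an interval. The main new tool is a nonconcentration theorem for the tangential energy, valid at a set of scales of density one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $u:\Omega\subseteq\R^n\to N$, $n\geq4$, be a minimizing harmonic map into a closed Riemannian manifold, and let $\Sing(u)$ be the set of points near which $u$ is not smooth. We write $\Tan(p)$ for the set of tangent maps at $p$, that is, of limits of $u_{p,r}(q)=u(p+rq)$ along sequences $r\to0$. The stratum $S^k(u)$ consists of the points at which no tangent map is invariant under a $(k+1)$-dimensional space of translations.

Schoen and Uhlenbeck \cite{SU} showed that $\Sing(u)=S^{n-3}(u)$ has dimension at most $n-3$. Simon \cite{Sim95} proved that it is $(n-3)$-rectifiable when $N$ is analytic. Naber and Valtorta \cite{NV} proved, for every smooth $N$, that each $S^k(u)$ is $k$-rectifiable and that $\Sing(u)$ has locally finite $\cH^{n-3}$-measure.

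Rectifiability provides $C^1$ submanifolds covering almost all of a set, with no modulus of continuity for their tangent planes. A covering by $C^{1,\alpha}$ submanifolds is a strictly stronger property \cite{AS}. To our knowledge, all finer results on the shape of $\Sing(u)$ rest on hypotheses which exclude gaps in it. Such hypotheses give H\"older continuous manifolds for $N=S^2$ in \cite{HL,LW}, and for certain topologically nontrivial singularities in \cite{Mis}. For minimal submanifolds, the $C^{1,\alpha}$ theory of \cite{Sim93} assumes both the absence of gaps and an integrability condition. In this paper we obtain $C^{1,\alpha}$ structure without assumptions of either kind.

\begin{definition}
Let $1\leq k\leq n-3$.
\begin{enumerate}
\item $S^k_\cyl(u)\subseteq S^k(u)$ is the set of points $p$ for which there is a $k$-plane $V_p$ such that every tangent map at $p$ is $V_p$-invariant and has singular set exactly $V_p$. The restriction of such a map to the unit sphere of $V_p^\perp$ is a smooth harmonic map, called its \emph{link}.
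\item For $p\in S^k_\cyl(u)$, the set $\Spec(p)\subseteq\R$ is the union of the spectra of the Jacobi operators of the links of all tangent maps at $p$. Our sign convention makes these spectra bounded below.
\item The \emph{excess} of $u$ with respect to a $k$-plane $V$ is
\[
X(p,r,V)=r^{2-n}\int_{B_r(p)}|\nabla_Vu|^2,\qquad\text{and}\qquad X(p,r)=\min_VX(p,r,V).
\]
\item A set is \emph{$(k,C^{1,\alpha})$-rectifiable} if $\cH^k$-almost all of it is covered by countably many $k$-dimensional $C^{1,\alpha}$ submanifolds. It is \emph{$(k,C^{1,1-})$-rectifiable} if each submanifold can be taken of class $C^{1,\alpha}$ for all $\alpha<1$.
\end{enumerate}
\end{definition}

\subsection{Results for Analytic Targets}

Our main result is the following.

\begin{theorem}[Structure of the Singular Set]\label{t:analytic}
Let $u:\Omega\subseteq\R^n\to N$ be a minimizing harmonic map into a closed real analytic Riemannian manifold. Then $\Sing(u)$ is $(n-3,C^{1,1-})$-rectifiable. More generally, for each $1\leq k\leq n-3$:
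\begin{enumerate}
\item for $\cH^k$-a.e.\ $p\in S^k_\cyl(u)$ and every $\alpha<1$ we have $X(p,r,V_p)=O(r^{2\alpha})$ as $r\to0$;
\item $S^k_\cyl(u)$ is $(k,C^{1,1-})$-rectifiable.
\end{enumerate}
\end{theorem}

\begin{remark}\label{r:top}
Suppose that every homogeneous minimizer $\R^j\to N$ with $j<m$ is constant, which is always true for $m=3$. By dimension reduction $\Sing(u)=S^{n-m}(u)$, and homogeneous minimizers on $\R^m$ are smooth away from $0$. By Theorem \ref{t:NV} below, $\cH^{n-m}$-a.e.\ singular point then lies in $S^{n-m}_\cyl(u)$. So (2) shows that the whole singular set is $(n-m,C^{1,1-})$-rectifiable.
\end{remark}

\begin{remark}
Conclusion (1) is false for $\alpha>1$, see Section \ref{s:sharp}.
\end{remark}

\subsection{Results for Smooth Targets}

Analyticity is used only to control $\Spec(p)$. The theorem behind Theorem \ref{t:analytic} holds for all smooth targets.

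\begin{theorem}[Structure for Smooth Targets]\label{t:smooth}
Let $u:\Omega\subseteq\R^n\to N$ be a minimizing harmonic map into a closed smooth Riemannian manifold. Then (1) and (2) of Theorem \ref{t:analytic} hold with $S^k_\cyl(u)$ replaced by
\begin{equation}\label{e:spec}
\big\{p\in S^k_\cyl(u):\ \Spec(p)\cap(-\infty,0)\text{ has empty interior}\big\}.
\end{equation}
Moreover, the set of $p\in S^{n-3}_\cyl(u)$ for which $\Spec(p)$ contains no interval $(-\frac14,-\frac14+\epsilon)$ is $(n-3,C^{1,1/2})$-rectifiable.
\end{theorem}

\begin{remark}
A point of $S^k_\cyl(u)$ outside \eqref{e:spec} has uncountably many tangent maps with pairwise different spectra. If $\dim N=2$, every harmonic sphere in $N$ lifts to a holomorphic or antiholomorphic map, and so is stable. Hence $\Sing(u)$ is $(n-3,C^{1,1-})$-rectifiable for every smooth closed surface $N$.
\end{remark}

\begin{remark}
Tangent maps into smooth targets need not be unique \cite{Wh}, and we have not been able to remove the spectral condition. We also treat only minimizers on Euclidean domains, whereas \cite{NV} covers stationary maps on Riemannian domains. The full singular set of a stationary map can have dimension $n-2$ \cite{JLY}.
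\end{remark}

\subsection{Outline of Proofs and Techniques}

Write $\R^n=\R^m_x\times\R^k_y$. A compact piece of $S^k_\cyl(u)$ is a graph $x=g(y)$ over a set $G\subseteq\R^k$. For $y\in G$ the slice $u(\cdot,y)$ is nearly conical at all scales, while over the gaps of $G$ we have no description of $u$. As in \cite{Sim93}, we seek decay by a blow-up: the derivative $\nabla_yu$, divided by its $L^2$ norm, converges to a Jacobi field on a cylinder. The difficulty is that $|\nabla_yu|^2$ might concentrate in the gaps, where the Jacobi field does not see it.

We exclude this in Section \ref{s:nonconc} with a competitor which equals one fixed slice over a whole cube of $\R^k$. It is attached to $u$ by a version of Luckhaus' skeleton construction \cite{Lu}, applied to the map $y\mapsto u(\cdot,y)$. If the excess is $\cE$, the error has to be $o(\cE)$. The only expensive cells lie above edges that cross gaps. We fill them with vortices, at the cost of a factor $\log(1/\cE)$. This is affordable provided the edges meet only gaps of size $o(1/\log(1/\cE))$.

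At scale $2^{-j}$ we may assume $\log(1/\cE)\leq2j$. In Section \ref{s:cubes} we show, by an argument in the spirit of the Marcinkiewicz integral, that at almost every point of any compact set, for a set of $j$ of density one, most lines miss all gaps of relative size at least $\eta/j$. The two estimates match exactly.

Nonconcentration gives a small gain in the exponent of the excess. In Section \ref{s:decay} we show that each gain removes further singular modes from the Jacobi field, which improves the exponent by almost one. Finitely many repetitions give every $\alpha<1$. We always compare slices of $u$ with each other (Section \ref{s:slices}) and never with a fixed tangent map. This is why slow convergence to a nonintegrable tangent map does no harm.

Decay estimates at almost every point are the known route to higher order rectifiability of varifolds \cite{Me,BDF}. For isolated singularities, differences of harmonic maps with aligned singular points and the linearized stationarity identity are used in \cite{Li}. Almost everywhere uniqueness of tangent maps in the top stratum, for analytic targets, goes back to \cite{Sim95}. We include a short proof of the version we need.

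\section{Preliminaries}

\subsection{Minimizing Harmonic Maps}

We embed $N$ isometrically in some $\R^L$. We write $\Pi$ for the nearest point projection onto $N$, and $\tau(v)$ for the tension of a map $v$, the tangential part of $\Delta v$. The following facts can be found in \cite{SU,Lu,Sim96}. Minimizers are stationary:
\begin{equation}\label{e:stat}
\int|\nabla u|^2\dv Y-2\sum_{i,j}\partial_iu\cdot\partial_ju\,\partial_iY^j=0\qquad\text{for }Y\in C_c^\infty(\Omega,\R^n).
\end{equation}
Hence $r^{2-n}\int_{B_r(p)}|\nabla u|^2$ is monotone in $r$ and locally bounded. Minimizers with bounded energy subconverge strongly in $W^{1,2}_{loc}$ to a minimizer, and smoothly away from its singular set. Tangent maps are homogeneous of degree zero, and they are nonconstant at singular points.

\begin{theorem}[$\epsilon$-Regularity {\cite[Section 2.3]{Sim96}}]\label{t:eps}
For each $\Lambda$ there is $\epsilon(n,N,\Lambda)>0$ such that if $r^{2-n}\int_{B_r}|\nabla u|^2\leq\Lambda$ and $\fint_{B_r}|u-a|\leq\epsilon$ for some $a\in\R^L$, then $u$ is smooth on $B_{r/4}$ and $|\nabla u|\leq C/r$ there.
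\end{theorem}

\begin{theorem}[Rectifiability of the Strata \cite{NV}]\label{t:NV}
$S^k(u)$ is countably $k$-rectifiable, and at $\cH^k$-a.e.\ point of it all tangent maps are invariant under one and the same $k$-plane.
\end{theorem}

\subsection{Jacobi Fields on Cones}

From now on $m=n-k\geq3$. Let $\phi:\R^m\to N$ be a nonconstant homogeneous minimizer, smooth away from $0$. Since $\phi$ is stable, the Jacobi eigenvalues $\mu$ of its link are at least $-(m-2)^2/4$. Expand a Jacobi field along $\phi$ in eigenfunctions of the link. Each coefficient is a combination of the powers $|x|^\gamma$ with $\gamma(\gamma+m-2)=\mu$, with a logarithm in the case of a double root. This gives the first two of the following facts.
\begin{enumerate}
\item[(J1)] A Jacobi field on a punctured ball which vanishes on an annulus is zero.
\item[(J2)] If $\beta(\beta-m+2)$ is not an eigenvalue, a Jacobi field on $\R^m\setminus\{0\}$ bounded by $C|x|^{-\beta}$ is zero.
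\item[(J3)] The fields $\psi_b=|x|\partial_b\phi$, $1\leq b\leq m$, are linearly independent eigenfunctions with eigenvalue $3-m$.
\end{enumerate}
The last holds because $e\cdot\nabla\phi$ is a nonzero Jacobi field of degree $-1$ for each $e\neq0$.

\subsection{Uniform Sets and Blow-up Sequences}\label{ss:uniform}

\begin{definition}
A compact set $K\subseteq S^k_\cyl(u)$ is \emph{uniform} if, whenever $p_i\in K$, $p_i\to p$ and $r_i\to0$, a subsequence of $u_{p_i,r_i}$ converges to an element of $\Tan(p)$.
\end{definition}

The compact set $\Tan(p)\subseteq L^2(B_1)$ is a Borel function of $p$, and $\dist(u_{p,r},\Tan(p))\to0$ as $r\to0$. Since $\cH^k$ is $\sigma$-finite on $S^k(u)$, the theorems of Lusin and Egorov show that countably many uniform sets cover almost all of $S^k_\cyl(u)$. We fix a uniform set $K$. Compactness gives the following.
\begin{enumerate}
\item[(U1)] $\bigcup_{p\in K}\Tan(p)$ is compact, $V_p$ is continuous on $K$, and for each $\mu$ the set $\{p\in K:\mu\notin\Spec(p)\}$ is open in $K$.
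\item[(U2)] $\dist(q-p,V_p)=o(|q-p|)$ uniformly for $p,q\in K$. Indeed, singular points converge to singular points.
\item[(U3)] $|V-V'|^2\leq C\big(X(p,r,V)+X(p,r,V')\big)$ for $p\in K$ and small $r$. Indeed, the form $e\mapsto r^{2-n}\int_{B_r(p)}|\partial_eu|^2$ has $m$ eigenvalues bounded away from zero.
\end{enumerate}

Fix $p_0\in K$. We call $\beta>0$ \emph{admissible} if $\beta(\beta-m+2)\notin\Spec(p_0)$. By (J3), $1$ is not admissible. Our arguments are local. Whenever an admissible exponent is chosen, we restrict attention to a compact neighborhood of $p_0$ in $K$ on which $\beta(\beta-m+2)\notin\Spec(p)$. Constants $C$ may depend on $u$, $K$ and these choices.

Put $M=100k$ and $R=100M$. By (U2), after shrinking $K$ around $p_0$ we may assume the following for every $k$-plane $V$ close to $V_{p_0}$. In orthogonal coordinates $(x,y)\in V^\perp\times V=\R^m\times\R^k$, the set $K$ is the graph of a function $g:G\to\R^m$ with Lipschitz constant at most $(1000M)^{-1}$. The letters $t$ and $\ell$ will denote dyadic numbers. For $y\in G$ and small $t$ set
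\begin{align*}
\cW(y,t)&=\{(x,y'):\ t/8\leq|x-g(y)|\leq8t,\ |y'-y|\leq Mt\},\\
\sigma(y,t)&=\sum_{j=0}^2t^{j+1}\sup_{\cW(y,t)}|\nabla^j\nabla_yu|,
\end{align*}
and define $\cW^*(y,t)$ with $16$ and $2M$ in place of $8$ and $M$. Since $K$ is uniform, $|\nabla^ju|\leq C_jt^{-j}$ on $\cW^*(y,t)$. There $\nabla_yu$ solves the linearized harmonic map equation, so interior estimates give
\begin{equation}\label{e:sigma}
\sigma(y,t)^2\leq Ct^{2-n}\int_{\cW^*(y,t)}|\nabla_yu|^2.
\end{equation}
The tension of a slice is the tangential part of $-\Delta_yu$. Hence
\begin{equation}\label{e:tension}
|\tau(u(\cdot,y))|\leq Ct^{-2}\sigma(y,t)\qquad\text{where }t/8\leq|x-g(y)|\leq8t.
\end{equation}

A \emph{blow-up sequence} is a sequence $u_i=u_{p_i,r_i}$ with $p_i\in K$, $p_i\to p$ and $r_i\to0$, written in the coordinates of planes $V_i\to V_p$. We denote the rescaled data by $G_i$ and $g_i$. We pass freely to subsequences, so that $u_i\to\phi(x)$, a tangent map at $p$. We have $g_i(0)=0$, and $g_i\to0$ uniformly on bounded sets.

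\section{Comparison of Slices}\label{s:slices}

Two slices through $K$ stay nearly conical all the way down to their singular points. In this section we use this to bound their difference by the tangential derivatives of $u$.

\begin{lemma}[Slice Comparison]\label{l:slices}
Let $\beta$ be admissible. There are $\epsilon_0,C>0$ with the following property. Let $y,y'\in G$ and $\ell\leq\epsilon_0$ satisfy $|y-y'|\leq M\ell$, and let $V$ be within $\epsilon_0$ of $V_{(g(y),y)}$. Put
\[
h=g(y')-g(y),\qquad\varsigma=\sup_{t\leq\ell}\,(t/\ell)^\beta\big(\sigma(y,t)+\sigma(y',t)\big),
\]
\[
w(x)=\begin{cases}u(g(y')+x,y')-u(g(y)+x,y)&\text{if }\beta<1,\\ u(g(y)+x,y')-u(g(y)+x,y)&\text{if }\beta>1.\end{cases}
\]
Then $|h|\leq C\ell\,\varsigma^{\min(1,1/\beta)}$ and
\[
|w|+|x||\nabla w|\leq C\varsigma\,(\ell/|x|)^\beta\qquad\text{for }0<|x|\leq4\ell,
\]
where for $\beta>1$ we also require $|x|\geq2|h|$.
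\end{lemma}

\begin{proof}
Rescale so that $\ell=1$, and let $\Theta=\sup_{|x|\leq6}|x|^\beta|w(x)|$, which is finite. If $\beta>1$ then $|h|^\beta\leq C\Theta$. Otherwise we could rescale a sequence of counterexamples by $|h|$, and the two slices would converge to the same map, although their limits are cones with different vertices.

Put $\Theta'=\Theta+|h|$ if $\beta<1$, and $\Theta'=\Theta$ if $\beta>1$. Subtracting the equations of the two slices and using \eqref{e:tension}, we get
\[
|\Delta w|\leq C\big(|x|^{-1}|\nabla w|+|x|^{-2}|w|+\varsigma|x|^{-2-\beta}\big)
\]
on $0<|x|\leq6$, with $|x|\geq\frac32|h|$ if $\beta>1$. By interior estimates it suffices to prove $\Theta'\leq C\varsigma$. Suppose instead that $\varsigma_i=o(\Theta'_i)$ along a sequence with $\epsilon_0\to0$.

This is a blow-up sequence, so $h_i\to0$ and both slices converge to the same cone $\phi$. The normal part of $w_i$ is $O(|w_i|^2)$. Therefore $w_i/\Theta_i'$ converges in $C^1_{loc}$ to a Jacobi field $\bar w$ on $B_6\setminus\{0\}$ with $|\bar w|\leq|x|^{-\beta}$. On $\frac12\leq|x|\leq6$ we have $|\nabla_yu_i|\leq\varsigma_i$ between the two slices. There the convergence is uniform and $\bar w=\bar h\cdot\nabla\phi$, where $\bar h=\lim h_i/\Theta_i'$ if $\beta<1$ and $\bar h=0$ if $\beta>1$. By (J1) this identity holds on all of $B_6\setminus\{0\}$. If $\beta<1$, the bound on $\bar w$ and (J3) force $\bar h=0$.

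In both cases, then, $\bar w=0$ and $\Theta_i/\Theta_i'\to1$. Choose $x_i$ with $|x_i|^\beta|w_i(x_i)|\geq\Theta_i/2$. Since $\bar w=0$, we have $\rho_i=|x_i|\to0$. Also
\begin{equation}\label{e:weighted}
|w_i(\rho_ix)|\leq2|w_i(x_i)|\,|x|^{-\beta}.
\end{equation}
The maps $w_i(\rho_ix)$ converge to $\phi''(x-e)-\phi'(x)$ for two cones $\phi',\phi''$. Here $e=0$ if $\beta<1$. If $\beta>1$ then $e=\lim h_i/\rho_i$, which is finite because $|h_i|^\beta\leq C\Theta_i\leq C\rho_i^\beta$. By \eqref{e:weighted} the limit is $O(|x|^{-\beta})$ at infinity. Hence $\phi''=\phi'$. If $\beta>1$ we also get $e\cdot\nabla\phi'=0$, so that again $e=0$.

Thus the two slices, rescaled by $\rho_i$, have the same limit. It follows that $w_i(\rho_i\,\cdot)/|w_i(x_i)|$ converges to a nonzero Jacobi field on $\R^m\setminus\{0\}$ bounded by $2|x|^{-\beta}$. This contradicts (J2).
\end{proof}

\section{Negligible Families of Cubes}\label{s:cubes}

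In this section we select the scales at which the competitor can be built. In Sections \ref{s:cubes}--\ref{s:decay} we assume $k\geq2$.

Take $V=V_{p_0}$ and consider the small dyadic cubes $Q\subseteq\R^k$ which meet $G$. A cube of generation $j$ has side $\ell(Q)=2^{-j}$, and $Q_j(y)$ is the one containing $y$. For each $Q$ fix $y_Q\in G\cap Q$, and let $p_Q=(g(y_Q),y_Q)$.

\begin{definition}
A family $\cB$ of cubes is \emph{negligible} if $\sum_{j:\,Q_j(y)\in\cB}1/j<\infty$ for a.e.\ $y\in G$.
\end{definition}

Finite unions of negligible families are negligible. By Kronecker's lemma, if $\cB$ is negligible then $\{j:Q_j(y)\in\cB\}$ has density zero for a.e.\ $y\in G$.

For $F\subseteq\R^k$, $A\geq1$ and $0<\eta<1$ we describe the gaps of $F$ of size at least $\eta/A$ by
\[
Z(F,A,\eta)=\big\{s\in B_{1/\eta}:\ |B_\rho(s)\setminus F|>\eta\rho^k\text{ for some }\rho\in[\eta/A,1/\eta]\big\}.
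\]
A cube $Q$ of generation $j$ is \emph{$\eta$-porous} if $\cH^{k-1}_\infty\big(Z(2^j(G-y_Q),j,\eta)\big)>\eta$, where $\cH^{k-1}_\infty$ is Hausdorff content.

\begin{lemma}[Porous Cubes]\label{l:porous}
For each $\eta$ the $\eta$-porous cubes form a negligible family.
\end{lemma}

\begin{proof}
Call a dyadic cube $H$, whether or not it meets $G$, light if $|H\setminus G|>6^{-k}\eta|H|$. If $|B_\rho(s)\setminus G|>\eta\rho^k$, then $s\in3H$ for a light cube $H$ with side in $[\rho,2\rho)$. Let $\mathcal L_\nu$ be the family of maximal light cubes among those of side at most $2^{-\nu}$ within distance $1$ of $G$. These cubes are disjoint. Let $C_\eta=\eta^{-1}+2\sqrt k$ and
\[
h_j(y)=\sum\Big\{(2^j\ell(H))^{k-1}:\ H\in\mathcal L_\nu,\ \ \frac{\eta2^{-j}}j\leq\ell(H)\leq2^{-j},\ \ \dist(y,H)\leq C_\eta2^{-j}\Big\}.
\]
Then
\[
\int\sum_j\frac{h_j(y)}j\,dy\leq C(\eta)\sum_{H}\ell(H)^{k-1}\sum_{j:\ 2^{-j}/j\leq\ell(H)/\eta}\frac{2^{-j}}j\leq C(\eta)\sum_H|H|<\infty.
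\]
So for a.e.\ $y$ we have $\sum_jh_j(y)/j<\infty$ for every $\nu$.

If $y$ is also a density point of $G$, choose $\nu$ so that no light cube of side at most $2^{-\nu}$ has $\dist(y,H)\leq C_\eta\ell(H)$. For large $j$, the set $Z$ attached to $Q_j(y)$ is then covered, before rescaling, by the cubes $3H$ with $H$ counted in $h_j(y)$. Thus $h_j(y)\geq c(k)\eta$ whenever $j$ is large and $Q_j(y)$ is $\eta$-porous.
\end{proof}

We will also need most of the scales below a given one to be good. Given $\cB$, call $(y,j)$ \emph{$\eta$-crowded} if for some integer $0\leq l\leq j/\eta$ more than $\eta(l+1)$ of the cubes $Q_j(y),\dots,Q_{j+l}(y)$ lie in $\cB$. Let $\cB^*_\eta$ consist of the cubes $Q$ such that, with $j$ the generation of $Q$,
\[
\big|\{y\in G\cap\eta^{-1}Q:\ (y,j)\text{ is $\eta$-crowded}\}\big|>\eta|Q|.
\]

\begin{lemma}\label{l:crowded}
If $\cB$ is negligible, so is $\cB^*_\eta$.
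\end{lemma}

\begin{proof}
Fix $y$. Selecting from left to right, cover the crowded $j$ by disjoint intervals $[j,j+l]$ as in the definition. On each of them the weight $1/j$ varies by a factor of at most $1+1/\eta$. Hence
\[
\Sigma(y):=\sum_{j:\,(y,j)\text{ crowded}}\frac1j\leq C(\eta)\sum_{j:\,Q_j(y)\in\cB}\frac1j<\infty\qquad\text{for a.e.\ }y\in G.
\]
Let $G^\nu=\{y\in G:\Sigma(y)\leq\nu\}$. Consider the cubes $Q$ for which the crowded points of $G^\nu\cap\eta^{-1}Q$ have measure greater than $\eta|Q|/2$. They satisfy $\sum|Q|/j\leq C(\eta)\int_{G^\nu}\Sigma<\infty$, so they form a negligible family. Every other cube of $\cB_\eta^*$ has $|\eta^{-1}Q\setminus G^\nu|\geq\eta|Q|/2$, and a density point of $G^\nu$ lies in only finitely many such cubes. Now let $\nu\to\infty$.
\end{proof}

\begin{definition}
A blow-up sequence is \emph{controlled} by positive numbers $\cE_i\to0$ if
\[
\int_{B_R}|\nabla_yu_i|^2\leq\cE_i\qquad\text{and}\qquad\cH^{k-1}_\infty\big(Z(G_i,\log(1/\cE_i),\eta)\big)\to0\quad\text{for every }\eta.
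\]
\end{definition}

In particular $|B_\rho\setminus G_i|\to0$ for every $\rho$. For a cube $Q$ put
\[
X_Q=X(p_Q,R\ell(Q))+\ell(Q)^2,
\]
and let $V_Q$ be a plane attaining $X(p_Q,R\ell(Q))$.

\begin{lemma}\label{l:controlled}
Let $Q_i$ have generation $j_i\to\infty$, and suppose that $Q_i$ is not $\frac1i$-porous. Then, along a subsequence, the points $p_{Q_i}$, radii $\ell(Q_i)$ and planes $V_{Q_i}$ define a blow-up sequence controlled by $\cE_i=R^{n-2}X_{Q_i}$.
\end{lemma}

\begin{proof}
If $p_{Q_i}\to p$, then $\cE_i\to0$, and $V_{Q_i}\to V_p$ by (U3). Extend $g$ to $\R^k$ with the same Lipschitz constant. Projecting its graph to $V_{Q_i}$ gives a $2$-bi-Lipschitz homeomorphism of $\R^k$ which fixes $0$ and carries $2^{j_i}(G-y_{Q_i})$ to $G_i$. Since $\log(1/\cE_i)\leq2j_i$, the condition on $Z$ follows.
\end{proof}

\section{The Nonconcentration Theorem}\label{s:nonconc}

In this section and the next we assume that the interval $(\frac{m-2}2,\frac{m-1}2)$ contains an admissible exponent. Within this section we call it $\beta$. Note that $\beta<1$ if $m=3$, and $\beta>1$ if $m\geq4$.

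\begin{theorem}[Nonconcentration]\label{t:nonconc}
If a blow-up sequence is controlled by $\cE_i$, then $\cE_i^{-1/2}\nabla_yu_i$ is precompact in $L^2_{loc}(B_R)$.
\end{theorem}

\subsection{Reduction to Pure Concentration}

It is enough to treat the case in which no excess remains away from the axis.

\begin{proposition}\label{p:pure}
Let $u_i$ be controlled by $\cE_i$, and suppose that $\int_{B_R\cap\{|x|>\rho\}}|\nabla_yu_i|^2=o(\cE_i)$ for each $\rho>0$. Then $\int_{B_{1/10}}|\nabla_yu_i|^2=o(\cE_i)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:nonconc}]
By interior estimates, $v_i=\cE_i^{-1/2}\nabla_yu_i$ subconverges smoothly away from $\{x=0\}$ to some $v\in L^2(B_R)$. Thus $|v_i|^2\rightharpoonup|v|^2+\nu$ for a measure $\nu$ on the axis. We must show that $\nu=0$.

Suppose not. Since $\nu$ is singular, at $\nu$-a.e.\ point $q$ there are radii $s_j\to0$ with
\[
\int_{B_{2Rs_j}(q)}|v|^2=o\big(\nu(B_{2Rs_j}(q))\big),\qquad0<\nu(B_{2Rs_j}(q))\leq C\nu(B_{s_j/20}(q)).
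\]
Rescale $u_{i(j)}$ by $s_j$ about a point of the graph of $g_{i(j)}$ within distance $s_j/j$ of $q$. If $i(j)$ grows fast enough, we obtain a blow-up sequence controlled by $2s_j^{2-n}\nu(B_{2Rs_j}(q))\,\cE_{i(j)}$. It satisfies the hypothesis of Proposition \ref{p:pure} and violates its conclusion.
\end{proof}

The rest of the section proves Proposition \ref{p:pure}. We drop the index $i$, and $o(\cdot)$ and $O(\cdot)$ refer to $i\to\infty$. We will introduce two parameters $\epsilon$ and $\delta$. The terms $o(\cdot)$ and $O(\cdot)$ may depend on them, but the constants $C$ do not.

\subsection{The Energy of Slices}

Put $A=\log(1/\cE)$ and $b=2\beta-m+2\in(0,1)$. For $y\in G\cap B_M$ let
\[
T(y)=\sum_{t\leq1}t^{m-2}\sigma(y,t)^2,\qquad T_\ell(y)=\sum_{t\leq1}\min(1,t/\ell)^b\,t^{m-2}\sigma(y,t)^2.
\]
A given point lies in $\cW^*(y,t)$ for boundedly many $t$ and, for each of them, for a set of $y$ of measure at most $Ct^k$. So \eqref{e:sigma} and the hypothesis give
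\begin{equation}\label{e:T}
\int_{G\cap B_M}T\leq C\cE,\qquad\int_{G\cap B_M}T_\ell=o(\cE)\quad\text{for each fixed }\ell.
\end{equation}

We first give all slices the same boundary values. Let $\zeta(x,y)$ be a cutoff supported in $\{5<|x|<7,\ |y|<M\}$. For $|y|\leq M/2$ we require it to be independent of $y$ and equal to $1$ near $|x|=6$. Put
\[
u'=\Pi\big(u+\zeta\,(u(x,0)-u)\big).
\]
Then $\|u'-u\|_{C^2}\leq C\sigma(0,1)=o(\cE^{1/2})$. Since $u$ is smooth and harmonic on the support of $\zeta$, the energies of $u'$ and $u$ differ by $o(\cE)$.

Let $D=B^m_6$, let $\|\cdot\|$ be the norm of $L^2(D)$, and let $\cY$ be the set of $\gamma\in W^{1,2}(D,N)$ with boundary values $u(\cdot,0)$. Write $E(\gamma)=\int_D|\nabla\gamma|^2$. We regard $u'$ as an $L^2(D)$-valued Sobolev map
\[
f:B^k_{M/2}\to\cY,\qquad f(y)=u'(\cdot,y),\qquad\int\|\nabla f\|^2\leq C\cE.
\]
Since $u$ is minimizing, every $\cY$-valued Sobolev map $\tilde f$ which agrees with $f$ outside a compact set $P\subseteq B_{M/2}$ satisfies
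\begin{equation}\label{e:min}
\int_P\|\nabla f\|^2+E(f)\leq\int_P\|\nabla\tilde f\|^2+E(\tilde f)+o(\cE),
\end{equation}
with an error independent of $\tilde f$.

\begin{lemma}[Expansion of the Energy]\label{l:expand}
Fix $\psi\in C_c^\infty(B^m_4)$ equal to $1$ on $B^m_3$. Let $y\in G\cap B_{M/2}$, let $h\in\R^m$ be small, and put $U(x)=f(y)(x-\psi(x)h)$ and $c=g(y)+h$. Then for $\gamma\in\cY$ and $w=\gamma-U$,
\[
\Big|E(\gamma)-E(f(y))-\int_D|\nabla w|^2\Big|\leq C\int_D\frac{|w|^2}{|x-c|^2}+C\big(T(y)+|h|^2+\cE\big).
\]
\end{lemma}

\begin{proof}
Let $r=|x-c|$. Since $|\nabla U|\leq C/r$ and $w$ is bounded, we may integrate by parts to get
\[
E(\gamma)-E(U)=\int|\nabla w|^2-2\int\Delta U\cdot w.
\]
The normal parts of $\Delta U$ and of $w$ are bounded by $Cr^{-2}$ and $C|w|^2$. By \eqref{e:tension}, $\int r^2|\tau(U)|^2\leq C(T(y)+|h|^2)$. This proves the estimate with $E(U)$ in place of $E(f(y))$.

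A change of variables shows that $E(U)-E(f(y))$ differs from $h\cdot F(y)$ by at most $C|h|^2$, where
\[
F_e(y)=\int_D|\nabla_xu|^2\partial_e\psi-2\,\partial_eu\cdot\partial_{\nabla\psi}u\ dx\qquad\text{for unit }e\in\R^m.
\]
The integrand is supported away from the axis, so $|\nabla_yF|\leq C\cE^{1/2}$ on $B_{M/2}$. Now apply \eqref{e:stat} to $Y=\psi(x)\zeta_0(y)e$, where $\zeta_0\geq0$ is a smooth radial function in $B^k_1$ with integral one. Every term other than $\int\zeta_0F_e$ contains a factor $\nabla_yu$. Hence $|\int\zeta_0F|\leq C\cE^{1/2}$, and so $|F(y)|\leq C\cE^{1/2}$.
\end{proof}

Next we find a slice through $K$ whose energy is almost the lowest, on average. Let $J_0=[-\frac12,\frac12)^k$.

\begin{lemma}[The Reference Slice]\label{l:reference}
There is $\vartheta(k)>0$ such that for each $\epsilon\in(0,\frac12)$ we can find $y_*\in G\cap J_0$ with $T(y_*)=O(\cE)$ and $T_1(y_*)=o(\cE)$, for which $\cV(\gamma)=E(\gamma)-E(f(y_*))$ satisfies
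\[
\int_{J_0}|\cV(f)|\leq C\epsilon^{-1}\cE,\qquad\int_{J_0}\cV_-(f)\leq C\epsilon^\vartheta\cE.
\]
\end{lemma}

\begin{proof}
Write $e(y)=E(f(y))$ and $I(y_1)=\cE+\int_{B_1(y_1)}\|\nabla f\|^2|y-y_1|^{1-k}dy$. For a fixed $1<\kappa<k/(k-1)$ we have $\|I\|_{L^\kappa(B_{M/4})}\leq C\cE$.

Let $\Phi$ be the radial map of $B_1(y_1)$ which sends radius $\rho$ to $(2\rho-1)_+$. It pushes Lebesgue measure forward to $|B_{1/2}|\delta_{y_1}+\mathsf j(y-y_1)\,dy$, where $\mathsf j$ is radial and $\mathsf j(y)\leq C|y|^{1-k}$. For a.e.\ $y_1\in B_{M/4}$ we may take $\tilde f=f\circ\Phi$ in \eqref{e:min}. This gives
\begin{equation}\label{e:lower}
e\geq e*\mathcal K-CI,\qquad\text{where }\mathcal K=|B_{1/2}|^{-1}(1-\mathsf j)1_{B_1},\quad\int\mathcal K=1.
\end{equation}

The stress tensor $|\nabla u'|^2\delta_{ij}-2\partial_iu'\cdot\partial_ju'$ has divergence $-2\tau(u')\cdot\nabla u'$. Its $y$-components are $o(\cE)$ and vanish off the support of $\zeta$. Since $\nabla_yu'=0$ near $\partial D$, integration over $D$ gives
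\begin{equation}\label{e:stress}
\Big|\partial_a\big(e+\|\nabla f\|^2\big)-2\sum_{a'}\partial_{a'}\langle\partial_af,\partial_{a'}f\rangle\Big|\leq\cE\qquad\text{in }\mathcal D'(B_{M/2}).
\end{equation}
Write $\mathcal K-\zeta_0=\dv\xi$, where $\xi$ is radial, supported in $\overline B_1$, and $|\nabla\xi|\leq C|y|^{1-k}$. Convolving \eqref{e:stress} with $\xi$ gives $|e*\mathcal K-e*\zeta_0|\leq CI$. Convolving it with $\zeta_0$ gives $|e*\zeta_0-\bar e|\leq C\cE$ for a constant $\bar e$. With \eqref{e:lower} we obtain
\begin{equation}\label{e:lower2}
e-\bar e\geq-CI\quad\text{a.e.\ on }B_{M/4},\qquad\text{and then}\qquad\int_{J_0}|e-\bar e|\leq C\cE.
\end{equation}

Let $J^\epsilon\subseteq J_0$ be a set of measure $\epsilon$ on which $e$ is no larger than anywhere on $J_0\setminus J^\epsilon$. For large $i$ we have $|J^\epsilon\cap G|\geq\epsilon/2$. By \eqref{e:T}, \eqref{e:lower2} and Chebyshev's inequality, there is $y_*\in J^\epsilon\cap G$ with $|e(y_*)-\bar e|+T(y_*)\leq C\cE/\epsilon$ and $T_1(y_*)=o(\cE)$. This gives the first estimate.

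Averaging over $J_0\setminus J^\epsilon$ shows that $e(y_*)\leq\bar e+C\cE$. Hence $\cV_-(f)\leq CI\,1_{J^\epsilon}$, and H\"older's inequality gives the second estimate.
\end{proof}

\subsection{Interpolation between Slices}

We now build a family of slices out of slices through $K$, and contract it cheaply to $f(y_*)$.

Choose $\eta=\eta_i\to0$ so slowly that $\eta\geq1/A$ and that $Z=Z(G,A,\eta)$ still satisfies $\cH^{k-1}_\infty(Z)\to0$. Let $\ell_0\in[\eta/A,2\eta/A)$ be dyadic. Thus
\begin{equation}\label{e:l0}
A\ell_0\to0,\qquad\ell_0\geq A^{-2}.
\end{equation}
Subdivide $J_0$ dyadically down to side $\ell_0$. Let $\cU$ be the union of the cubes of side $\ell_0$ in $[-\frac38,\frac38)^k$ which are not contained in $Z$. Call a cube $J$ of the subdivision \emph{full} if $|J\setminus G|\leq2^{-k-1}|J|$.

Let $\cM$ be the Hardy--Littlewood maximal function of $\|\nabla f\|1_{B_{M/2}}$, and put $\mathfrak e=\cM^2+|\cV(f)|$. Then $\int_{J_0}\mathfrak e=O(\cE)$. Set $y_{J_0}=y_*$. For every other full cube $J$, Chebyshev's inequality gives a point $y_J\in G\cap\frac12J$ with
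\begin{equation}\label{e:yJ}
\begin{gathered}
T_{\ell(J)}(y_J)\leq C\fint_{G\cap J}T_{\ell(J)},\qquad T(y_J)\leq C\fint_{G\cap J}T,\\
|\cV(f(y_J))|+\fint_J\Big(\fint_{[y_J,s]}\mathfrak e\Big)ds\leq C\fint_J\mathfrak e.
\end{gathered}
\end{equation}
Here and below, points and grids are chosen outside the null sets on which the usual trace and Lebesgue point properties of $f$ fail. Put $g_J=g(y_J)$ and $z_0=\frac34\ell_0$.

\begin{lemma}[Interpolation]\label{l:interp}
There is a map $\Gamma:\cU\times[z_0,1]\to\cY$, continuous into $L^2(D)$, with $\Gamma(\cdot,1)=f(y_*)$ and
\begin{equation}\label{e:Gamma}
\int_{\cU\times[z_0,1]}\|\nabla\Gamma\|^2=o(\cE),\qquad\int_{\cU\times[z_0,1]}\cV_+(\Gamma)=O(\cE).
\end{equation}
On the cubes $J\subseteq\cU$ of side $\ell_0$, the map $\hat f=\Gamma(\cdot,z_0)$ has the following properties.
\begin{enumerate}
\item $\hat f(y_J)=f(y_J)$.
\item The mean of $\|\nabla\hat f\|^2+\cV_+(\hat f)$ over $J$, and over any segment in $J$ starting at $y_J$, is at most a number $e_J$, where $\sum_J|J|e_J=O(\cE)$.
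\item For $s\in J$ we have $|\nabla_x\hat f(s)|\leq C/|x-c|$ for some $c=c(s)$. This point, and the points $g_{J'}$ for adjacent cubes $J'\subseteq\cU$, lie within $\cE^{1/(m-1)-o(1)}$ of $g_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: cells and weights.} Attach to each $J\neq J_0$ the cell $J\times(\ell(J)/2,\ell(J)]$, and to $J_0$ the cell $J_0\times(\frac12,\infty)$. Let $d(s,z)$ be the distance to the union of the cell boundaries. Let $\omega_J(s,z,r)$ be the characteristic function of the cell of $J$, mollified in $(s,z)$ at radius $r/100$.

For $(s,z)\in\cU\times[z_0,1]$ and $r\leq2z$ these weights sum to one, and their first derivatives are bounded by $C/r$. By the definition of $\cU$, only full cubes have nonzero weight. Only one weight is nonzero if $r<100d$.

For a full cube $J$ of side $\ell$, consider the full cubes $J'$ whose cells touch or equal the cell of $J$. Let $T^J$ be the sum of the numbers $T_{\ell(J')}(y_{J'})$. Let $\varsigma_J$ be the largest of the numbers $\varsigma$ of Lemma \ref{l:slices} for the triples $(y_J,y_{J'},\ell)$. Then
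\begin{equation}\label{e:varsigma}
\ell^{m-2}\varsigma_J^2\leq CT^J.
\end{equation}
In particular $\varsigma_J\leq\cE^{1/2-o(1)}$, by \eqref{e:T}, \eqref{e:l0} and \eqref{e:yJ}. Let $t_*=\cE^a$ for a fixed $a\in(\frac1{m-1},\frac1{2\beta})$. Then
\begin{equation}\label{e:tstar}
\max_J\varsigma_J\,t_*^{-\beta}\to0,\qquad t_*^{m-1}/\ell_0=o(\cE).
\end{equation}
By Lemma \ref{l:slices}, $|g_J-g_{J'}|$ is at most $C\ell\varsigma_J$ if $m=3$, and it is $o(t_*)$ if $m\geq4$.

\emph{Step 2: the definition of $\Gamma$.} Define a number $\iota$ and a center $c=c(s,z)$ by
\[
\iota=1,\quad c=\sum_J\omega_J(s,z,z)g_J\quad\text{if }m=3;\qquad\iota=0,\quad c=\sum_J\omega_J(s,z,t_*)g_J\quad\text{if }m\geq4.
\]
On the cell of $J$ we have $|\nabla c|\leq C\varsigma_J$ in the first case and $|\nabla c|\leq1$ in the second. Put
\[
r=|x-c|,\qquad x^*=c+\max\Big(1,\frac{t_*-d}r\Big)(x-c),\qquad s'=s+(2z-1)_+(y_*-s).
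\]
With a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, set
\[
\Gamma(s,z)(x)=\Pi\Big[\big(1-\chi(r/z)\big)f(s')(x)+\chi(r/z)\sum_J\omega_J(s,z,r)\,f(y_J)\big(x^*+\iota(g_J-c)\big)\Big].
\]
Whenever two of the weights $\omega_J(s,z,r)$ are nonzero we have $|x^*-c|\geq t_*/2$. So by Lemma \ref{l:slices} and \eqref{e:tstar} the points being averaged are $o(1)$ apart, and $\Gamma$ is well defined. It is locally Lipschitz in $(x,s,z)$ away from $x=c$, with all first derivatives bounded by $C/r$. For $m\geq4$ this uses that $c=g_J$ on the cell of $J$ unless $d<t_*/100$, in which case again $|x^*-c|\geq t_*/2$.

At the points $(s,1)$ and $(y_J,z_0)$ only one weight is nonzero and $x^*=x$. This proves $\Gamma(\cdot,1)=f(y_*)$, (1) and (3).

\emph{Step 3: pointwise estimates.} Let $(s,z)$ lie in the cell of $J$, and let $\ell=\ell(J)$. Let $U$ be the map of Lemma \ref{l:expand} with $y=y_J$ and $h=\iota(c-g_J)$, and let $w=\Gamma(s,z)-U$. If $r\leq2z$ and $\max(r,d)\geq t_*$, then $x^*=x$, and Lemma \ref{l:slices} gives
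\[
|w|+r|\nabla_xw|\leq C\varsigma_J(\ell/r)^\beta1_{\{r\geq d\}},\qquad r|\nabla_{s,z}\Gamma|\leq C\varsigma_J+C\varsigma_J(\ell/r)^\beta1_{\{r\geq d\}}.
\]
Here we used that $(x,s')\in\cW(y_J,\ell)$ when $z\leq r\leq2z$. If $r\geq2z$, choose $t\in[\ell,1]$ comparable to $r$ with $(x,s')\in\cW(y_J,t)$. Then
\[
|w|+r|\nabla_xw|+r|\nabla_{s,z}\Gamma|\leq C\sigma(y_J,t)+C\iota\,\ell\varsigma_J/r.
\]
On the remaining set $\{r,d<t_*\}$ we use only that $w$ is bounded, together with the gradient bounds on $\Gamma$ and $U$. Integrating in $x$ and using \eqref{e:varsigma} and Lemma \ref{l:expand}, we find
\begin{equation}\label{e:pointwise}
\|\nabla\Gamma\|^2\leq C\mathfrak k,\qquad\cV_+(\Gamma)\leq|\cV(f(y_J))|+C\big(T(y_J)+\cE+\mathfrak k\big),
\end{equation}
where $\mathfrak k=T^J(\ell/d)^b+t_*^{m-2}1_{\{d<t_*\}}$.

\emph{Step 4: integration.} Let $\Sigma_\ell=\sum_{\ell(J)=\ell}|J|T^J$. By \eqref{e:T}, \eqref{e:yJ} and Lemma \ref{l:reference}, $\Sigma_\ell=O(\cE)$ uniformly in $\ell$, and $\Sigma_\ell=o(\cE)$ for each fixed $\ell$. Since $b<1$, the mean of $(\ell/d)^b$ over each cell is bounded. Hence
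\[
\int_{\cU\times[z_0,1]}\mathfrak k\leq C\sum_{\ell\leq1}\ell\,\Sigma_\ell+Ct_*^{m-1}/\ell_0=o(\cE).
\]
With \eqref{e:yJ} and \eqref{e:pointwise} this proves \eqref{e:Gamma}.

Finally, let $J$ have side $\ell_0$. For $s\in J$ and $0\leq\theta\leq1$ we have $d(y_J+\theta(s-y_J),z_0)\geq(1-\theta)\ell_0/4$. So the mean of $\mathfrak k(\cdot,z_0)$ over $[y_J,s]$, like its mean over $J$, is at most $CT^J+Ct_*^{m-1}/\ell_0$. This proves (2).
\end{proof}

\subsection{Filling Short Loops}

It remains to join $f$ to $\hat f$ above a line. For a $\cY$-valued map $H$ write
\[
\mathcal F(H)=\int\|\nabla H\|^2+\cV_+(H).
\]
Let $I=[s_1,s_2]\subseteq\cU$ be a segment of length $\ell_0$ parallel to a coordinate axis. Let $y_1,y_2$ be the points $y_J$ of the cubes of side $\ell_0$ which contain $s_1,s_2$.

We define a loop $\gamma$ on the boundary of $I\times[0,z_0]$. On the bottom it is $f$, and on the top it is $\hat f$. On the side above $s_j$ it follows $f$ along the segment from $s_j$ to $y_j$, and then $\hat f$ along the same segment back to $s_j$. This is continuous by Lemma \ref{l:interp}(1), and it depends only on $s_j$. Put
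\[
\mathfrak a_I=\cE+T(y_1)+|\cV(f(y_1))|+\Big(\fint_{[y_1,s_1]}+\fint_I+\fint_{[y_2,s_2]}\Big)\big(\mathfrak e+\|\nabla\hat f\|^2+\cV_+(\hat f)\big).
\]

\begin{lemma}[Vortex Filling]\label{l:vortex}
If $\ell_0\mathfrak a_I=O(\cE)$, then $\gamma$ extends to a Sobolev map $H:I\times[0,z_0]\to\cY$ with $\mathcal F(H)\leq CA\ell_0^2\,\mathfrak a_I$.
\end{lemma}

\begin{proof}
Define $\lambda$ by $\lambda^m=A\ell_0^2\mathfrak a_I$. By \eqref{e:l0}, $\lambda=\cE^{1/m+o(1)}$. Hence $\lambda=o(\ell_0)$, $\log(\ell_0/\lambda)\leq A$ and $\mathfrak a_I\leq\lambda^{m-2}$. Identify the rectangle, by a bi-Lipschitz map, with the disc $\Delta_{\ell_0}$ of radius $\ell_0$, and use polar coordinates $(\rho,\theta)$. Let $U=f(y_1)$, $r=|x-g(y_1)|$ and $w(\theta)=\gamma(\theta)-U$. Since the loop passes through $U$,
\begin{equation}\label{e:loop}
\sup_\theta\|w\|^2+\int\|\partial_\theta w\|^2d\theta\leq C\lambda^m/A,\qquad\int\cV_+(\gamma)\,d\theta\leq C\mathfrak a_I.
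\end{equation}
Splitting the integral at $r=\lambda$ gives $\int_D|w|^2r^{-2}\leq C\lambda^{m-2}$. Lemma \ref{l:expand} then gives
\begin{equation}\label{e:loop2}
\int\!\!\int_D\big(|\nabla w|^2+|w|^2r^{-2}\big)\,dx\,d\theta\leq C\lambda^{m-2}.
\end{equation}

We claim that $|w|=o(1)$ uniformly on $\{r\geq\lambda\}$. By \eqref{e:loop} it suffices to show that $|\nabla_x\gamma|\leq C/\lambda$ on $\{r\geq\lambda/2\}$. For the slices of $\hat f$ this follows from Lemma \ref{l:interp}(3).

For a slice $f(y)$, the point $y$ lies on the polygon $y_1s_1s_2y_2$. The integral of $\cM^2$ over this polygon is at most $C\ell_0\mathfrak a_I$. So it contains a point $y'$ with $|y'-y|\leq\lambda$ and $\cM(y')^2\leq C\ell_0\mathfrak a_I/\lambda$. The pointwise Poincar\'e inequality gives
\[
\fint_{B_{2\lambda}(y')}\|f-U\|\leq C\lambda\cM(y')+\|f(y')-U\|=o(\lambda^{m/2}).
\]
Let $\lambda/2\leq r\leq1$, and let $\kappa>0$ be small and fixed. Since $|\nabla U|\leq C/r$, the mean oscillation of $u$ on $B_{\kappa\lambda}(x,y)$ is at most $C\kappa+o(1)$. Theorem \ref{t:eps} gives $|\nabla u(x,y)|\leq C/\lambda$. For $r\geq1$ the gradient is bounded anyway. The claim follows.

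Now define $H$. For $\lambda\leq\rho\leq\ell_0$ let $H=\gamma(\theta)$. By \eqref{e:loop}, this region contributes at most
\[
C\log(\ell_0/\lambda)\,\lambda^m/A+C\ell_0^2\mathfrak a_I\leq C\lambda^m
\]
to $\mathcal F(H)$. For $\rho\leq\lambda$ and $r\geq\lambda$ let $H=\Pi(U+\rho w/\lambda)$, which is defined by the claim. The difference $\tilde w=H-U$ satisfies
\[
|\tilde w|\leq C|w|,\qquad|\nabla\tilde w|\leq C\big(|\nabla_xw|+\lambda^{-1}|w|+\lambda^{-1}|\partial_\theta w|\big),
\]
where $\nabla\tilde w$ is taken in all $m+2$ variables. By \eqref{e:loop} and \eqref{e:loop2},
\begin{equation}\label{e:fill}
\int|\nabla\tilde w|^2+|\tilde w|^2r^{-2}\leq C\lambda^m,
\end{equation}
the integral being over $\{r\geq\lambda\}\times\Delta_\lambda$.

By \eqref{e:loop}--\eqref{e:fill} there is $\lambda'\in[\lambda,2\lambda]$ such that $H$ has energy at most $C\lambda^{m-1}$ on the boundary of the cell $\{r\leq\lambda'\}\times\Delta_\lambda$. Inside this cell we redefine $H$ as the homogeneous extension of its boundary values, which has energy at most $C\lambda^m$. Then \eqref{e:fill} holds over all of $D\times\Delta_\lambda$. By Lemma \ref{l:expand}, the disc $\Delta_\lambda$ contributes at most $C\lambda^m+C\lambda^2\mathfrak a_I\leq C\lambda^m$ to $\mathcal F(H)$.
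\end{proof}

\subsection{Proof of Proposition \ref{p:pure}}

Fix a small dyadic $\delta$. Let $P$ be the translate of $[-\frac14,\frac14]^k$ by a vector chosen uniformly at random in $[-\frac18,\frac18]^k$. Subdivide $\partial P$ into cubes of side $\delta$, and let $\cS^j$ be the $j$-skeleton. Each skeleton has at most $C\delta^{1-k}$ faces.

A ball of radius $\rho$ meets $\cS^1$ with probability at most $C(\delta)\rho^{k-1}$. Hence $\cS^1$ misses $Z$, and so lies in $\cU$, with probability tending to one. Divide $\cS^1$ into segments $I$ of length $\ell_0$. By \eqref{e:yJ} and Lemma \ref{l:interp}(2), each $\mathfrak a_I$ has expectation $O(\cE)$ on this event. By Fubini's theorem and Chebyshev's inequality we can therefore fix $P$ so that $\cS^1\subseteq\cU$ and
\begin{gather}
\delta^{k-1-j}\int_{\cS^j}\|\nabla f\|^2+|\cV(f)|\leq C\epsilon^{-1}\cE\qquad\text{for }1\leq j\leq k-1,\label{e:skeleta}\\
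\sum_I\ell_0\mathfrak a_I=O(\cE),\qquad\int_{\cS^1\times[z_0,1]}\|\nabla\Gamma\|^2=o(\cE),\qquad\int_{\cS^1\times[z_0,1]}\cV_+(\Gamma)=O(\cE).\notag
\end{gather}

The fillings of Lemma \ref{l:vortex} fit together on $\cS^1\times[0,z_0]$. Their total cost is at most $CA\ell_0\sum_I\ell_0\mathfrak a_I$, which is $o(\cE)$ by \eqref{e:l0}. Followed by $\Gamma$, they give a homotopy $H$ on $\cS^1\times[0,1]$ from $f$ to $f(y_*)$, with $\int\cV_+(H)=O(\cE)$ and $\int\|\nabla H\|^2\leq\kappa_i^2\cE$ for some positive $\kappa_i\to0$. Compress $[0,1]$ to $[0,\kappa_i]$, and extend by the constant $f(y_*)$, at which $\cV$ vanishes. We obtain a map $H$ on $\cS^1\times[0,\delta]$ with $\mathcal F(H)=o(\cE)$.

Now let $H=f$ on $\partial P\times\{0\}$ and $H=f(y_*)$ on $\partial P\times\{\delta\}$. For $j=2,\dots,k-1$ in turn, extend $H$ homogeneously into each cube of $\cS^j\times[0,\delta]$. These cubes have dimension at least three. So the value of $\mathcal F$ on each is at most $C\delta$ times its value on the boundary. By \eqref{e:skeleta},
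\[
\mathcal F\big(H|_{\partial P\times[0,\delta]}\big)\leq C\delta\epsilon^{-1}\cE+o(\cE).
\]

Place $H$ on the inner collar of $\partial P$ of width $\delta$, by a map with bi-Lipschitz constant $C$. Fill the rest of $P$ with $f(y_*)$. Using this map in \eqref{e:min}, together with Lemma \ref{l:reference}, gives
\[
\int_P\|\nabla f\|^2\leq\int_P\cV_-(f)+C\mathcal F(H)+o(\cE)\leq C\big(\epsilon^\vartheta+\delta\epsilon^{-1}\big)\cE+o(\cE).
\]
The cube $P$ contains $B^k_{1/10}$. Letting $i\to\infty$, then $\delta\to0$, and then $\epsilon\to0$ proves the proposition. \qed

\section{Decay of the Excess}\label{s:decay}

In this section we turn nonconcentration into decay. We return to the cubes of Section \ref{s:cubes}, and set $X_Q=0$ if $Q$ misses $G$.

\begin{definition}
For $\beta\in\R$, property $\mathrm D(\beta)$ holds if there are an integer $\mu\geq1$ and a negligible family $\cB$ such that
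\begin{equation}\label{e:D}
\fint_QX_{Q_{j+\mu}(y)}\,dy\leq2^{2\beta\mu}X_Q
\end{equation}
for every cube $Q\notin\cB$ with $p_Q$ in some neighborhood of $p_0$. Here $j$ is the generation of $Q$.
\end{definition}

The balls $B_{R\ell(Q')}(p_{Q'})$ of the descendants $Q'$ of generation $j+\mu$ lie in $B_{R\ell(Q)}(p_Q)$ and have bounded overlap. So for every cube the left side of \eqref{e:D} is at most $C2^{(m-2)\mu}X_Q$. Thus, if $\mathrm D(\beta)$ holds, there is $\Lambda\geq1$ such that for each $j$ the sequence
\begin{equation}\label{e:mart}
2^{-2\beta\mu a}\,\Lambda^{-\#\{0\leq a'<a:\ Q_{j+a'\mu}(y)\in\cB\}}\,X_{Q_{j+a\mu}(y)},\qquad a=0,1,2,\dots,
\end{equation}
is a nonnegative supermartingale.

\begin{lemma}[The First Gain]\label{l:first}
$\mathrm D(\beta_0)$ holds for some $\beta_0<\frac{m-2}2$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{l:porous}, for each $i$ there is a cube $Q_i$ of generation $j_i\geq i$ which is not $\frac1i$-porous and satisfies
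\[
\fint_{Q_i}X_{Q_{j_i+i}(y)}\,dy>\tfrac12\,2^{(m-2)i}X_{Q_i}.
\]
Consider the controlled sequence of Lemma \ref{l:controlled}. The balls of the descendants lie in $B_{R/2}\cap\{|x|\leq\rho_i\}$ for some $\rho_i\to0$. Using the plane $V_{Q_i}$ in each of them, we see that this set carries at least $\cE_i/C$ of the integral of $|\nabla_yu_i|^2$. This contradicts Theorem \ref{t:nonconc}.
\end{proof}

\begin{proposition}[Improvement of the Exponent]\label{p:improve}
Let $\beta\in(0,\frac{m-2}2)$ be admissible, and suppose that $\mathrm D(\beta_0)$ holds for some $\beta_0<\beta$. Then $\mathrm D(\beta')$ holds for every $\beta'>\beta-1$.
\end{proposition}

\begin{proof}
Let $\cB$ be the family given by $\mathrm D(\beta_0)$. Let $Q_i$ be any cubes of generation $j_i\geq i$ which are neither $\frac1i$-porous nor in $\cB^*_{1/i}$, and let $u_i\to\phi$ be the associated controlled sequence. The constants below do not depend on this sequence.

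Along a subsequence, $\cE_i^{-1/2}(u_i(x,y)-u_i(x,0))$ converges smoothly away from the axis to a section $w$ of $\phi^*TN$. By Theorem \ref{t:nonconc},
\begin{equation}\label{e:strong}
\cE_i^{-1/2}\partial_{y_a}u_i\to v_a=\partial_{y_a}w\qquad\text{strongly in }L^2_{loc}(B_R).
\end{equation}
The $v_a$ are Jacobi fields away from the axis, and $\int_{B_R}|v|^2\leq1$. Let $r=|x|$. On each sphere $\{r,y\text{ fixed}\}$ we split $v=v^\top+v^\perp$, where $v^\top$ is the $L^2$ projection onto the span of the $\psi_b$. By (J3) both parts are Jacobi fields. We split $w$ in the same way.

\emph{Step 1: a growth bound for $w^\perp$.} Let $G_i'\subseteq G_i\cap B_{M/2}$ correspond to the points $y\in G$ for which $(y,j_i)$ is not $\frac1i$-crowded. Then $|B_{M/2}\setminus G_i'|\to0$. These points lie in boundedly many cubes $Q'$ of generation $j_i+1$, each with $X_{Q'}\leq C\cE_i$. Write $X_l(y)$ for the value of $X_Q$ on the cube of generation $j_i+l$ attached to $y\in G_i'$.

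Fix $\beta_1$ with $\max(\beta_0,0)<\beta_1<\beta$. By \eqref{e:mart} and the definition of crowded points, for large $i$,
\[
\int_{G_i'}X_l\leq C2^{2\beta_1l}\cE_i\qquad\text{for }1\leq l\leq j_i/\beta.
\]
By (U3), the plane of the cube of generation $j_i+l$ differs from $V_{Q_i}$ by at most $C(\cE_i^{1/2}+X_1^{1/2}+\dots+X_l^{1/2})$. By \eqref{e:sigma} the same expression bounds $\sigma(y,2^{-l})$. For $l>j_i/\beta$ we simply have $2^{-\beta l}\sigma(y,2^{-l})\leq C2^{-j_i}\leq C\cE_i^{1/2}$. Altogether,
\[
\int_{G_i'}\sup_{t\leq1}\,t^{2\beta}\sigma(y,t)^2\,dy\leq C\cE_i.
\]

Apply Lemma \ref{l:slices} at unit scale to pairs $y,y'\in G_i'$, and divide by $\cE_i^{1/2}$. On a fixed sphere $|x|=r$, the difference estimated there becomes
\[
w(x,y')-w(x,y)+\bar h\cdot\nabla\phi(x)+o(1+|\bar h|).
\]
Here $\bar h=0$ if $\beta>1$. If $\beta<1$, then $\bar h=\cE_i^{-1/2}(g_i(y')-g_i(y))$, which is bounded in $L^2(G_i'\times G_i')$. The projection removes the term $\bar h\cdot\nabla\phi$. In the limit we get, for $0<r\leq4$,
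\begin{equation}\label{e:growth}
\int_{B_{M/2}}\int_{B_{M/2}}\big\|w^\perp(r\,\cdot,y')-w^\perp(r\,\cdot,y)\big\|^2_{L^2(S^{m-1})}\,dy\,dy'\leq Cr^{-2\beta}.
\end{equation}

\emph{Step 2: the estimate for $v^\perp$.} Let $\xi$ be a mollification of $v^\perp$ in $y$, or any $y$-derivative of one. By \eqref{e:growth}, its norm in $L^2(S^{m-1})$ at radius $r$ is $O(r^{-\beta})$.

Let $\zeta$ be a cutoff vanishing near the axis. Since $\xi$ is a Jacobi field, the index form of the cylinder evaluated at $\zeta\xi$ equals $\int|\nabla\zeta|^2|\xi|^2$. Since $\phi$ is stable on $\R^m$, it follows that
\[
\int|\nabla_y(\zeta\xi)|^2\leq\int|\nabla\zeta|^2|\xi|^2.
\]
Cutting off at distance $\rho$ from the axis costs $O(\rho^{m-2-2\beta})$, which tends to zero. So the inequality holds for all cutoffs supported in $B^m_4\times B^k_{M/2}$. We iterate it and then remove the mollification. Since $\int|v|^2\leq1$, this bounds every $y$-derivative of $v^\perp$ in $L^2_{loc}$, up to the axis.

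Let $\zeta_1(y)$ be a cutoff in $B_{M/2}$ equal to $1$ on $B_{M/3}$. For $t\leq1$ and every integer $\nu$ we now have, by \eqref{e:growth} and the bounds just proved,
\[
\int_{t\leq|x|\leq2t}\|\zeta_1v^\perp(x,\cdot)\|^2_{H^{-1}}\,dx\leq Ct^{m-2\beta},\qquad\int_{t\leq|x|\leq2t}\|\zeta_1v^\perp(x,\cdot)\|^2_{H^\nu}\,dx\leq C_\nu.
\]
Given $\epsilon>0$, interpolation with $\nu$ large and the Sobolev embedding give $\int_{t\leq|x|\leq2t}\sup_y|\zeta_1v^\perp|^2dx\leq C_\epsilon t^{m-2\beta-\epsilon}$. Hence, for small $\epsilon$,
\begin{equation}\label{e:perp}
\int_{B_\rho(0,y_1)}|v^\perp|^2\leq C_\epsilon\,\rho^{n-2\beta-\epsilon}\qquad\text{for }|y_1|\leq M/4,\ \rho\leq1.
\end{equation}

\emph{Step 3: the estimate for $v^\top$.} Put $h_{ab}(r,y)=r\langle v_a(r\,\cdot,y),\psi_b\rangle_{L^2(S^{m-1})}$. Then $\iint h_{ab}^2r^{m-3}dr\,dy\leq C$ and $\partial_{y_{a'}}h_{ab}=\partial_{y_a}h_{a'b}$.

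Let $\zeta(r,y)$ be a test function which is independent of $r$ near $r=0$. Apply \eqref{e:stat} to $u_i$ with $Y=(\partial_{y_a}\zeta)\,e_b$, where $e_b\in\R^m$. The terms containing $\partial_r\zeta$ are supported away from the axis, and in them we integrate by parts in $y_a$. Dividing by $\cE_i^{1/2}$ and passing to the limit, we get
\[
\int\partial_r\zeta\Big(\frac{x_b}r\,\nabla\phi\cdot\nabla v_a-\partial_rv_a\cdot\partial_b\phi\Big)+\sum_{a'}\partial_{y_a}\partial_{y_{a'}}\zeta\ v_{a'}\cdot\partial_b\phi=0.
\]
Since the link is harmonic and $v_a$ is tangent to $N$,
\[
\int_{S^{m-1}}\frac{x_b}r\,\nabla\phi\cdot\nabla v_a=-r^{-2}\langle v_a,\psi_b\rangle_{L^2(S^{m-1})}.
\]
The identity therefore reads
\[
\iint\big(-\partial_r\zeta\,\partial_rh_{ab}+h_{ab}\,\Delta_y\zeta\big)\,r^{m-3}\,dr\,dy=0.
\]

Regard $h_{ab}$ and $\zeta$ as functions of $(x',y)\in\R^{m-2}\times\R^k$, with $r=|x'|$. Then $h_{ab}\in L^2$ and $\int h_{ab}\Delta\zeta=0$. Every $O(m-2)$-invariant test function is a $W^{2,2}$ limit of such $\zeta$, so $h_{ab}$ is harmonic across $x'=0$, by Weyl's lemma. By (J3) it follows that $v_a^\top=\sum_bH_{ab}(r,y)\partial_b\phi$ with $|H|+|\nabla H|\leq C$ on $B^m_2\times B^k_{M/3}$. With \eqref{e:perp} we obtain
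\begin{equation}\label{e:linear}
\int_{B_\rho(0,y_1)}\sum_a\Big|v_a-\sum_bH_{ab}(0,y_1)\partial_b\phi\Big|^2\leq C_\epsilon\,\rho^{n-2\beta-\epsilon}.
\end{equation}

\emph{Step 4: conclusion.} Fix $\mu$ with $R2^{-\mu}\leq1$. Let $Q_i'$ be any descendant of $Q_i$ of generation $j_i+\mu$ which meets $G$. After rescaling, $p_{Q_i'}$ subconverges to a point $(0,y_1)$ with $|y_1|\leq M/4$. We estimate $X_{Q_i'}$ using the plane spanned by the vectors $\partial_{y_a}-\cE_i^{1/2}\sum_bH_{ab}(0,y_1)e_b$. By \eqref{e:strong} and \eqref{e:linear},
\[
\limsup_{i\to\infty}X_{Q_i'}/X_{Q_i}\leq C_\epsilon\,2^{(2\beta-2+\epsilon)\mu},
\]
with $C_\epsilon$ independent of $\mu$ and of the sequence. Choose $\epsilon$, and then $\mu$, so that the right side is less than $2^{2\beta'\mu}$. If $\mathrm D(\beta')$ failed, then by Lemmas \ref{l:porous} and \ref{l:crowded} we could choose each $Q_i$ to violate \eqref{e:D} for this $\mu$ and $\beta'$. That is a contradiction.
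\end{proof}

\section{Proof of the Main Theorems}

\subsection{Proof of Theorem \ref{t:smooth}}

We first prove the decay (1). If $k=1$ we add a variable on which $u$ does not depend. This preserves minimality and $\Spec(p)$, and (1) for the new map implies (1) for $u$. So we may assume $k\geq2$.

Let $K$ be uniform, let $p_0\in K$ belong to the set \eqref{e:spec}, and let $0<\alpha<\alpha'<1$. The admissible exponents are dense in $(0,m-2)$, so Sections \ref{s:nonconc} and \ref{s:decay} apply. Lemma \ref{l:first} and finitely many applications of Proposition \ref{p:improve} give $\mathrm D(-\alpha')$ near $p_0$.

For a.e.\ $y\in G$ in this neighborhood, the supermartingale \eqref{e:mart} is bounded and the exponent of $\Lambda$ in it is $o(a)$. Hence $X_{Q_j(y)}\leq C(y)2^{-2\alpha j}$. By (U3) the planes $V_{Q_j(y)}$ converge to $V_p$, where $p=(g(y),y)$, at the rate $2^{-\alpha j}$. Therefore $X(p,r,V_p)=O(r^{2\alpha})$. Countably many such neighborhoods cover almost all of \eqref{e:spec}, and letting $\alpha\to1$ along a sequence proves (1).

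We turn to (2), for any $k\geq1$. By (1), almost all of \eqref{e:spec} is covered by countably many small uniform sets $K$, each of which has an admissible exponent $\beta<1$ and satisfies
\[
X(p,r,V_p)\leq C_\alpha r^{2\alpha}\qquad\text{for all }p\in K,\ r\leq r_0\text{ and }0<\alpha<1.
\]
Let $p,q\in K$ be close, with $\ell/2<|p-q|\leq\ell$. By (U3),
\begin{equation}\label{e:W1}
|V_p-V_q|\leq C_\alpha|p-q|^\alpha.
\end{equation}
Take $V=V_p$. By \eqref{e:sigma} and \eqref{e:W1}, at both points $\sigma(\cdot,t)\leq C_\alpha\ell^\alpha$ for all $t\leq\ell$. Lemma \ref{l:slices} now gives
\begin{equation}\label{e:W2}
\dist(q-p,V_p)\leq C_\alpha|p-q|^{1+\alpha}.
\end{equation}

Write $K$ as the graph of $g$ over a fixed plane, and $V_{(g(y),y)}$ as the graph of a linear map $g'(y)$. Then \eqref{e:W1} and \eqref{e:W2} are Whitney's $C^{1,\alpha}$ conditions for the jet $(g,g')$. Whitney's extension operator does not depend on $\alpha$ \cite[Chapter VI]{St}. So $g$ extends to a function of class $C^{1,\alpha}$ for all $\alpha<1$, which proves (2).

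For the last assertion of the theorem we have $m=3$, and $\beta(\beta-1)=(\beta-\frac12)^2-\frac14$. By hypothesis there are admissible exponents arbitrarily close to $\frac12$ on both sides. Lemma \ref{l:first} and one application of Proposition \ref{p:improve} give $\mathrm D(-\alpha')$ for some $\alpha'>\frac12$. The argument above then applies with $\alpha=\frac12$. \qed

\subsection{Proof of Theorem \ref{t:analytic}}

If the tangent map at $p$ is unique, then $\Spec(p)$ is discrete. By Theorem \ref{t:smooth} and Remark \ref{r:top}, it remains to prove the next lemma. The idea of integrating the \L ojasiewicz inequality along the singular set is Simon's \cite{Sim95}.

\begin{lemma}
If $N$ is analytic, the tangent map is unique at $\cH^k$-a.e.\ point of $S^k_\cyl(u)$.
\end{lemma}

\begin{proof}
Let $E_S$ be the energy of maps $S^{m-1}\to N$. We use the \L ojasiewicz--Simon inequality \cite{Sim83,Sim96}: for each smooth harmonic $\phi:S^{m-1}\to N$ there are $\kappa\in(1,2)$ and $C$ such that
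\[
|E_S(v)-E_S(\phi)|^\kappa\leq C\|\tau(v)\|_{L^2}^2
\]
for all $v$ that are $C^3$-close to $\phi$. Let $K$ be as in Section \ref{ss:uniform}. By (U1) the constants can be taken uniform over the links of all tangent maps at points of $K$.

Fix a smooth function $\varphi$ with $\varphi'<0$ on $[0,1)$ and $\varphi=0$ on $[1,\infty)$. Put
\[
\theta_r(p)=r^{2-n}\int\varphi\Big(\frac{|q-p|^2}{r^2}\Big)|\nabla u|^2dq,\qquad W(p,r)=r^{-n}\int_{B_r(p)}|(q-p)\cdot\nabla u|^2dq.
\]
By \eqref{e:stat} with radial fields, $\theta_r(p)$ decreases to a limit $\theta_0(p)$ as $r\to0$, and $W(p,r)\leq C(\theta_{4r}(p)-\theta_{2r}(p))$. We claim that for $p\in K$ and small $r$,
\begin{equation}\label{e:loj}
(\theta_r(p)-\theta_0(p))^\kappa\leq C\mathcal Q,\qquad\text{where }\mathcal Q=W(p,2r)+X(p,2r).
\end{equation}

Rescale so that $p=0$ and $r=1$, and use the coordinates of an optimal plane. Then $\int_{B_2}|\nabla_yu|^2+|x\cdot\nabla_xu|^2\leq C\mathcal Q$. Apply \eqref{e:stat} to $Y=(ax,0)$, where
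\[
a(x,y)=\chi(|x|)\int_0^1\varphi(s^2|x|^2+|y|^2)\,s^{m-3}\,ds
\]
and $\chi$ is a cutoff equal to $1$ on $[0,1]$ and supported in $[0,\frac32)$. We have $(m-2)a+x\cdot\nabla_xa=\varphi(|x|^2+|y|^2)-\psi(|x|,y)$, for a fixed function $\psi$ supported in $\{1\leq|x|\leq\frac32,\ |y|\leq1\}$. Hence
\[
\theta_1(p)=\iint\psi(\rho,y)\,E_S(u(\rho\,\cdot,y))\,\rho^{m-3}\,d\rho\,dy+O(\mathcal Q).
\]
The same identity for a tangent map expresses $\theta_0(p)$, with no error term. On the support of $\psi$, the maps $u(\rho\,\cdot,y)$ are $C^3$-close to the link of a tangent map at $p$. Their tension is $O(\mathcal Q^{1/2})$, by interior estimates for the Jacobi fields $q\cdot\nabla u$ and $\nabla_yu$. The \L ojasiewicz--Simon inequality now gives \eqref{e:loj}.

Identify $K$ with $G$. Fix a large $j_0$, and let $G_j$ be the set of $y\in G$ such that $|G\cap Q_l(y)|\geq\frac12|Q_l(y)|$ for $j_0\leq l\leq j$. Let $y\in G_j$, and let $c$ be a large dimensional integer. Then $G\cap Q_j(y)$ contains $k+1$ points, affinely independent uniformly at scale $2^{-j}$, at which $W(\cdot,2^{c-2-j})$ is at most twice its mean over $G\cap Q_j(y)$. Subtracting the corresponding radial derivatives bounds $X(y,2^{1-j})$ by a multiple of that mean.

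Put $F_j=\int_{G_j}(\theta_{2^{-j}}-\theta_0)$. The sets $G_j$ decrease, so \eqref{e:loj} gives
\[
F_j^\kappa+\int_{G_j}W(\cdot,2^{1-j})\leq C\int_{G_j}\big(\theta_{2^{c-j}}-\theta_{2^{-j}}\big)\leq C(F_{j-c}-F_j).
\]
This recursion implies $F_j\leq Cj^{-1/(\kappa-1)}$, and $1/(\kappa-1)>1$. The Cauchy--Schwarz inequality on the blocks $2^l\leq j<2^{l+1}$ then gives
\[
\sum_j\int_{G_j}W(\cdot,2^{1-j})^{1/2}<\infty.
\]
For $r,r'\in[2^{-j},2^{1-j}]$ we have $\|u_{p,r}-u_{p,r'}\|_{L^2(B_1)}\leq CW(p,2^{1-j})^{1/2}$. So the tangent map is unique at a.e.\ point of $\bigcap_jG_j$. Every density point of $G$ lies in this set for some $j_0$.
\end{proof}

\section{Sharpness of the Results}\label{s:sharp}

\subsection{Sharpness of the Decay Rate}

Let $u:\R^3\times\R^{n-3}\to S^2\times S^1$ be given by
\[
u(x,y)=\big(x/|x|,\ e^{\mathrm iy_1}\big).
\]
The first factor is minimizing \cite{Lin}. The second is minimizing on balls, as one sees by lifting competitors to $\R$. So $u$ is a minimizer with an analytic target. At every singular point $X(p,r,V_p)=|B_1|\,r^2$. Hence Theorem \ref{t:analytic}(1) fails for every $\alpha>1$.

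\subsection{Remaining Questions}

This example limits the decay of the excess, but not the smoothness of the singular set. We do not know whether $\Sing(u)$ is $C^2$-rectifiable, or whether (1) holds with $\alpha=1$. Our argument discards a set of scales of density zero, and so cannot reach the endpoint.

The spectral condition of Theorem \ref{t:smooth} enters only through (J2), in Lemma \ref{l:slices}. We do not know whether it is necessary. Finally, we prove nothing about the points of the lower strata whose tangent maps have singular links.

\end{document}
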